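\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[divide={2.45cm,*,2.45cm}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{nothm}{Theorem}
\newtheorem*{nocor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\is}{\mathrm{is}}
\newcommand{\Rep}{\mathfrak{Rep}}
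\newcommand{\Mod}{\mathfrak{Mod}\text{-}}
\newcommand{\cind}{\textnormal{c-ind}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Pro-$p$-Iwahori invariants for reductive groups]{Pro-$p$-Iwahori invariants for reductive groups and equivalences with Hecke modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a connected reductive group over a nonarchimedean local field $F$ of residual characteristic $p$. Taking pro-$p$-Iwahori invariants sends the smooth mod-$p$ representations of $\bG(F)$ generated by such invariants to modules over the pro-$p$-Iwahori-Hecke algebra. We prove that this functor is an equivalence exactly when the adjoint group of $\bG$ is anisotropic, or $F=\qp$ and all of its isotropic simple factors are $\mathbf{PGL}_2$. In every other case, the source category is not abelian, and the adjoint functor takes some finite-dimensional module to a non-admissible representation. There is no restriction on $\bG$, $F$ or $p$.
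\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about smooth mod-$p$ representations of $p$-adic groups has been obtained by passing to Hecke modules. Let $F$ be a nonarchimedean local field of residual characteristic $p$, let $\bG$ be a connected reductive $F$-group, and let $I$ be a pro-$p$-Iwahori subgroup of $G=\bG(F)$. Over a field $k$ of characteristic $p$, every nonzero smooth representation of $G$ has nonzero $I$-invariants, and these form a right module over the pro-$p$-Iwahori-Hecke algebra $\cH$. Writing $\Rep^I_k(G)$ for the category of smooth representations generated by their $I$-invariants, we obtain a faithful functor
$$\cI:\Rep_k^I(G)\longrightarrow \Mod\cH,\qquad \pi\longmapsto\pi^I,$$
with left adjoint $\cT(\mm)=\mm\otimes_\cH\cind_I^G(1)$. In this article we determine when $\cI$ is an equivalence.

Ollivier (\cite{Oll09}) proved the equivalence for $\mathrm{GL}_2(\qp)$, with $p$ acting trivially, and gave counterexamples for $\mathrm{GL}_2$ over other fields. The first of the two main results of Kozio\l's article \cite{Koz16} states that, for $p\nmid n$, the equivalence holds for $\mathrm{GL}_n(F)$ if and only if it holds for $\mathrm{SL}_n(F)$. He deduced that it holds for $\mathrm{SL}_2(\qp)$ when $p>2$. Using a non-flatness theorem of Ollivier and S\'echerre (\cite{OSe11}), he also showed that it fails for $\mathrm{SL}_3(F)$ when the residue field is $\fp$ and $p>3$. Ollivier and Schneider (\cite{OSc18}) then treated $\mathrm{SL}_2(\qp)$ for all $p$, and Abe (\cite{Abe19}) obtained an equivalence between subcategories of principal series type for general $G$.

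Further counterexamples come from universal supersingular representations. These are non-admissible for $\mathrm{GL}_2$ over a proper extension of $\qp$ (\cite{Sch11}, \cite{Hen19}, \cite{CJS26}). They are also non-admissible for $\mathrm{GL}_n$, $n\geq3$, when $F/\qp$ is unramified, $p$ is large and the weight lies deep in a suitable alcove (\cite{FLLMR26}); see \cite{Xu24} for a related result on $\mathrm{U}(2,1)$. The most general negative result we know of is a recent theorem of Kozio\l\ (\cite{Koz26}). It says that $\cI$ is not an equivalence if $\bG$ is split and not a torus, $F\neq\qp$, and $p>7$ (or $p>3$, if the residue field is larger than $\fp$).

We remove all of these hypotheses. Let $\bG^{\is}$ denote the product of the isotropic $F$-simple factors of the adjoint group of $\bG$.

\begin{nothm}[Theorem \ref{main}]
Let $\bG$ be any connected reductive $F$-group and $k$ any field of characteristic $p$. The following are equivalent.
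\begin{enumerate}
\item The functor $\cI$ is an equivalence of categories.
\item The category $\Rep_k^I(G)$ is abelian.
\item The category $\Rep_k^I(G)$ is stable under passing to subrepresentations.
\item The representation $\cT(\mm)$ is admissible for every finite-dimensional $\cH$-module $\mm$.
\item Either $\bG^{\is}$ is trivial, or $F=\qp$ and $\bG^{\is}\cong(\mathbf{PGL}_2)^r$ for some $r$.
\end{enumerate}
\end{nothm}

For $\mathrm{GL}_n(F)$ and $\mathrm{SL}_n(F)$ with $n\geq2$, the equivalence therefore holds exactly when $n=2$ and $F=\qp$. When (5) fails, condition (2) shows that no other functor can identify $\Rep^I_k(G)$ with a module category, and condition (4) shows that restricting to modules of finite length does not help. The answer is the same for torsion coefficients.

\begin{nocor}[Corollary \ref{rings}]
Conditions \textnormal{(1), (2), (3)} and \textnormal{(5)} remain equivalent if $k$ is replaced by any nonzero commutative ring in which $p$ is nilpotent.
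\end{nocor}

The implication (5)$\Rightarrow$(1) is a short deduction from the theorem of Ollivier and Schneider, by the method of \cite{Koz16}. The work lies in the converse. In Section \ref{algs} we show that it suffices to treat a suitable Levi subgroup, using results of Ollivier and Vign\'eras (\cite{OV18}). This leaves the groups of relative rank one, and the split groups of types $A_2$, $B_2$ and $G_2$ over $\qp$.

Section \ref{coh} explains how to produce $I$-invariant vectors from the first cohomology of a unipotent radical. The functors used there are those behind Emerton's derived ordinary parts (\cite{Eme10}); the action of spherical Hecke operators on such cohomology has been studied by Heyer (\cite{Hey23}). In Section \ref{rankone} we treat all groups of rank one at once. The relevant fact is that a transfer map vanishes unless the unipotent radical is $\qp$. Section \ref{ranktwo} concerns rank two. For $\mathrm{PGL}_3(\qp)$, the two spherical Hecke operators turn out to agree on the first cohomology up to a unit. As a by-product, the universal supersingular representation of trivial weight is non-admissible for every $p$, a case not covered by \cite{FLLMR26}. For $B_2$ and $G_2$ we start from a reducible representation of the finite reductive group and use a cocompact lattice. The proof is assembled in Section \ref{equivs}.

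\section{Notation}\label{notation}

The field $F$ may have characteristic $0$ or $p$. Algebraic groups are written in boldface and their groups of $F$-points in italics. Representations are smooth, with coefficients in $k$, and homomorphisms from topological groups to $k$ are continuous. For a set $X$, we write $k[X]$ for the vector space with basis $X$.

Fix a maximal split torus $\bS$ of $\bG$, and a chamber $C$ in the corresponding apartment of the adjoint Bruhat--Tits building. This building depends only on $\bG^\is$; see \cite{Tit79} for its basic properties. Facets are taken to be closed, and a \emph{panel} is a facet of codimension one. Let $G_C$ be the stabilizer of $C$, and $G_x$ the stabilizer of a vertex $x$. Let $I$ be the pro-$p$-Sylow subgroup of the Iwahori subgroup of $C$. It is normal in $G_C$, and
\begin{equation}\label{stab}
I\cap gG_Cg^{-1}=I\cap gIg^{-1}\qquad(g\in G).
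\end{equation}
A representation $\pi$ is admissible if and only if $\pi^I$ is finite-dimensional.

Put $\cC=k[G/I]\cong\cind_I^G(1)$ and $\cH=\End_G(\cC)$. For $g\in G$, let $T_g\in\cH$ send the coset $I$ to the sum of the cosets contained in $IgI$. The right action of $\cH$ on $\pi^I=\Hom_G(\cC,\pi)$ is then
$$vT_g=\sum_{i\in I/(I\cap gIg^{-1})}igv.$$
Let $\ell(g)$ be the gallery distance from $C$ to $gC$. We use two theorems of Vign\'eras (\cite{Vig16}, \cite{Vig14}).
\begin{enumerate}
\item[(H1)] The $T_g$ span $\cH$, and $T_aT_g=T_{ga}$ whenever $\ell(ga)=\ell(g)+\ell(a)$.
\item[(H2)] The center $\cZ$ of $\cH$ is a finitely generated $k$-algebra, and $\cH$ is a finitely generated $\cZ$-module.
\end{enumerate}
Finally, we denote by $\eta_\mm:\mm\to\cT(\mm)^I$ the unit of the adjunction.

\section{Hecke Modules and Reduction Steps}\label{algs}

\subsection{Two criteria}

The first criterion is extracted from \cite{Koz16}.

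\begin{lem}\label{unit}
The functor $\cI$ is an equivalence if and only if $\eta_\mm$ is bijective for all $\mm$.
\end{lem}

\begin{proof}
The adjoint of an equivalence is a quasi-inverse, which gives one direction. Conversely, let $\pi\in\Rep^I_k(G)$. The counit $\cT(\pi^I)\to\pi$ is surjective. If $\eta_{\pi^I}$ is bijective, then the counit is bijective on $I$-invariants. Its kernel then has no nonzero $I$-invariants, so it is zero.
\end{proof}

\begin{defn}
We say that $G$ \emph{satisfies $(\dagger)$} if there is a finite-dimensional $\cH$-module $\mm$ such that $\cT(\mm)^I$ contains an infinite-dimensional cyclic $\cH$-submodule.
\end{defn}

If $(\dagger)$ holds over $\fp$, then it holds over every $k$, by extension of scalars.

\begin{lem}\label{dagger}
If $G$ satisfies $(\dagger)$, then $\Rep^I_k(G)$ is not stable under subrepresentations, and $\cT(\mm)$ is non-admissible for some finite-dimensional $\mm$.
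\end{lem}

\begin{proof}
The second claim is clear. For the first, take $\mm$ as in $(\dagger)$, put $\pi=\cT(\mm)$ and $\nn=\eta_\mm(\mm)$, and choose $w\in\pi^I$ with $w\cH$ infinite-dimensional. The annihilator $\mathfrak b\subset\cZ$ of $\nn$ has finite codimension. By (H2) and the Artin--Rees lemma, $w\cH\mathfrak b^j\cap\nn=0$ for some $j$. As $w\cH/w\cH\mathfrak b^j$ is finite-dimensional, there is a nonzero $w'\in w\cH\mathfrak b^j$. Then $w'\cH\cap\nn=0$.

Generators of $\mm$ give a surjection $f:\cC^{\oplus r}\to\pi$ which maps the $I$-invariants onto $\nn$. Let $f':\cC\to\pi$ correspond to $w'$, and set
$$\pi'=\{(a,b)\in\cC^{\oplus r}\oplus\cC: f(a)=f'(b)\}.$$
The $G$-map $\pi'\to\pi$, $(a,b)\mapsto f'(b)$, is nonzero because $f$ is surjective. It sends $(\pi')^I$ into $w'\cH\cap\nn=0$. Thus the subrepresentation $\pi'$ of $\cC^{\oplus (r+1)}$ is not generated by its $I$-invariants.
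\end{proof}

\subsection{Change of group}

Let $\varphi:\bG_1\to\bG_2$ be either the projection $\bG\to\bG^\is$, or the natural map from the simply connected cover of $\bG^\is$ to $\bG$. We identify the two buildings, use the same chamber $C$, and attach a subscript to the objects of Section \ref{notation}. Then $\varphi(I_1)\subset I_2$, and $G_1$ is transitive on chambers. The groups $I_1$ and $I_2$ have the same orbits on chambers, namely the fibers of the retraction onto the apartment centered at $C$. The next lemma extends the comparison of universal modules in \cite[Section 4]{Koz16}.

\begin{lem}\label{change}
We have $\cC_2^{I_1}=\cC_2^{I_2}=\cH_2$, and the natural map $\cH_2\otimes_{\cH_1}\cC_1\to\cC_2$ is bijective. Moreover:
\begin{enumerate}
\item If $\cI_1$ is an equivalence, then so is $\cI_2$.
\item If $\bG_2$ is semisimple and $G_2$ satisfies $(\dagger)$, then so does $G_1$.
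\end{enumerate}
\end{lem}

\begin{proof}
Let $A_j\subset\cH_j$ be the subalgebra spanned by the $T_\omega$ with $\omega\in G_{j,C}$. It acts on $\cC_j$ by right translations, and $\varphi$ induces a homomorphism $A_1\to A_2$. In each $I_1$-orbit of chambers, choose a chamber $gC$ with $g\in G_1$. By \eqref{stab}, the cosets contained in the sets $I_1gI_1$ are in bijection with the chambers. They therefore form an $A_1$-basis of $\cC_1$, which is permuted by $I_1$. Since $I_1$ and $I_2$ have the same orbits on chambers, their images are precisely the cosets contained in the sets $I_2\varphi(g)I_2$. These form an $A_2$-basis of $\cC_2$ on which $I_1$ and $I_2$ have the same orbits. Taking orbit sums, we find
$$\cC_2=A_2\otimes_{A_1}\cC_1,\qquad \cC_2^{I_2}=\cC_2^{I_1}=A_2\otimes_{A_1}\cH_1.$$
This proves the first assertion. The right action of $\cH_1$ on $\cC_2^{I_1}=\cH_2$ commutes with left multiplication, so it comes from an algebra homomorphism $\cH_1\to\cH_2$. For every $\cH_2$-module $\mm$ we obtain $\cT_2(\mm)=\cT_1(\mm)$ as representations of $G_1$.

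The unit for $G_1$ is the composite $\mm\to\cT_2(\mm)^{I_2}\subset\cT_1(\mm)^{I_1}$. If it is bijective, so is the first arrow, and (1) follows from Lemma \ref{unit}. For (2), the group $G_{2,C}/I_2$ is finite and $\cH_2=\sum_\omega T_\omega\cH_1$. So if $w\cH_2$ is infinite-dimensional, then so is one of the modules $wT_\omega\cH_1$.
\end{proof}

\subsection{Levi subgroups}

Let $P=MN$ be a standard parabolic subgroup, for a set of simple roots adapted to $C$. Then $I_M=I\cap M$ is a pro-$p$-Iwahori subgroup of $M$; we write $\cH_M$ and $\cT_M$ for the associated objects. There is an induction functor $\Ind:\Mod\cH_M\to\Mod\cH$ such that $\Ind(\nn)$ is, as a vector space, a direct sum of a fixed finite positive number of copies of $\nn$ (\cite{Vig15}, \cite{OV18}). By \cite[Theorem 1]{OV18}, there are natural isomorphisms
\begin{equation}\label{ov}
(\Ind_P^G\tau)^I\cong\Ind(\tau^{I_M}),\qquad \Ind_P^G\cT_M(\nn)\cong\cT(\Ind(\nn)).
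\end{equation}
(The second is stated there as the equivalent isomorphism between right adjoints.)

\begin{lem}\label{levi}\hfill
\begin{enumerate}
\item If $\Rep_k^I(G)$ is stable under subrepresentations, then so is $\Rep_k^{I_M}(M)$.
\item If $\cT$ takes finite-dimensional modules to admissible representations, then so does $\cT_M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (2) is immediate from \eqref{ov}. For (1), let $\tau'\subset\tau$ with $\tau\in\Rep_k^{I_M}(M)$, and let $\tau''\subset\tau'$ be generated by $(\tau')^{I_M}$. As $\Ind_P^G$ is exact, the second isomorphism shows that $\Ind_P^G\tau$ lies in $\Rep^I_k(G)$. By hypothesis, so does $\Ind_P^G\tau'$. By the first isomorphism, its $I$-invariants lie in $\Ind_P^G\tau''$. Hence $\Ind_P^G(\tau'/\tau'')=0$, and $\tau'=\tau''$.
\end{proof}

\subsection{Some cyclic modules}

Let $x$ be a vertex of $C$, and $S_x$ the set of panels of $C$ containing $x$. For $s\in S_x$, let $n_s\in G$ lift the reflection in $s$. Let $J\subset S_x$ be stable under $G_C\cap G_x$. We define $\mm(x,J)$ to be the $\cH$-module with one generator $v$ and relations
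$$vT_\omega=v\quad(\omega\in G_C\cap G_x),\qquad vT_{n_s}=-v\quad(s\in J),\qquad vT_{n_s}=0\quad(s\in S_x\smallsetminus J).$$
We define $Y(x,J)$ to be the $G_x$-representation spanned by symbols $v_c$, indexed by the chambers $c\ni x$, subject to the $G_x$-translates of the relations
\begin{equation}\label{rel}
\sum_{c\supset s}v_c=0\quad(s\in J),\qquad v_c=v_C\quad(s\in S_x\smallsetminus J,\ c\supset s).
\end{equation}
We write $\cind_{G_x}^GY(x,J)=\bigoplus_{y\in Gx}Y_y$, where $Y_y$ is spanned by vectors $v_{y,c}$ with $c\ni y$. Let $c(y)$ be the chamber containing $y$ that is nearest to $C$, and put
$$e_y=\sum_{y'\in Iy}v_{y',c(y')}.$$

\begin{lem}\label{cyclic}
We have $\cT(\mm(x,J))\cong\cind_{G_x}^GY(x,J)$. If $Y(x,J)\neq0$, then the unit identifies $\mm(x,J)$ with the space having basis $\{e_y\}_{y\in I\backslash Gx}$.
\end{lem}

\begin{proof}
The representation $\cT(\mm(x,J))$ is generated by an $I$-fixed vector $v$, subject to the relations defining $\mm(x,J)$. The first of these says that $G_C\cap G_x$ fixes $v$, so we may set $v_{gC}=gv$ for $g\in G_x$. Then $vT_{n_s}$ is the sum of the $v_c$ with $c\supset s$ and $c\neq C$. For $s\in J$ we obtain the first relation in \eqref{rel}. For $s\notin J$, the translates of $vT_{n_s}=0$ say that each $v_c$ with $c\supset s$ equals $\sum_{c'\supset s}v_{c'}$. The number of chambers containing $s$ is $1$ modulo $p$, so this is equivalent to the second relation in \eqref{rel}. This proves the first claim.

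Let $g'\in G$ and $y=g'x$. Write $g'=ga$ with $a\in G_x$ and $gC=c(y)$. Then $\ell(g')=\ell(g)+\ell(a)$, so $T_{g'}=T_aT_g$. By (H1) again, $T_a$ is a product of operators occurring in the relations, so $vT_a\in kv$. Hence $\mm(x,J)$ is spanned by the elements $vT_g$. Such an element depends only on the orbit $Iy$, and it maps to $e_y$, because $y$ and $c(y)$ have the same stabilizer in $I$. If $Y(x,J)\ne0$, the $e_y$ are nonzero and have disjoint supports.
\end{proof}

\begin{cor}\label{vertices}
Let $X$ be a $G$-stable set of vertices, let $V=k[X]$, and let $\theta_1,\ldots,\theta_r\in\End_G(V)$. Then
$$V\big/\textstyle\sum_i\theta_iV\cong\cT\left(V^I\big/\sum_i\theta_iV^I\right).$$
\end{cor}

\begin{proof}
The representation $Y(x,\emptyset)$ is the trivial character. Applying the lemma to each orbit in $X$ shows that the counit $\cT(V^I)\to V$ is bijective. Now use the right exactness of $\cT$.
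\end{proof}

\section{Cohomology of Unipotent Radicals}\label{coh}

In Sections \ref{coh}--\ref{ranktwo} we take $k=\fp$. Let $z=\nu(t)$, where $\nu$ is a cocharacter of $\bS$ and $t\in F^\times$ has positive valuation. Let $M$ be the centralizer of $\nu$, and let $N$ and $N^-$ be the unipotent subgroups contracted by conjugation by $z$ and $z^{-1}$, respectively. For a representation $\pi$ of $MN$, set
$$H^i_c(N,\pi)=\varinjlim_{N'}H^i(N',\pi),$$
where $N'$ runs over the compact open subgroups of $N$ and the transition maps are corestrictions. The group $MN$ acts on this space, with $N$ acting trivially. The limit is filtered, so short exact sequences give $M$-equivariant long exact sequences. We call an element \emph{torsion} if it is killed by a nonzero polynomial in $z$.

\begin{lem}\label{shapiro}
For a compact open subgroup $N'\subset N$, there is an isomorphism $H^1_c(N,k[N/N'])\cong\Hom(N',k)$, compatible with conjugation. If $N'\subset N''$, then the projection $k[N/N']\to k[N/N'']$ induces corestriction, and the map $k[N/N'']\to k[N/N']$ given by summing over fibers induces restriction.
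\end{lem}

\begin{proof}
The space $k[N/N']$ is the union of the $k[N_1/N']$, for $N_1\supset N'$ compact open. Thus
$$H^1_c(N,k[N/N'])=\varinjlim_{N_1} H^1(N_1,k[N_1/N']).$$
Shapiro's lemma identifies each term with $H^1(N',k)$, compatibly with the transition maps. The last assertion is the usual description of corestriction and restriction through Shapiro's lemma.
\end{proof}

\begin{lem}\label{transfer}
Let $N_2\subset N$ be a closed normal subgroup with abelian quotient. Write $N/N_2$ additively, and let $n\mapsto\bar n$ be the projection. Let $N'\subset N''$ be compact open subgroups, with images $\Lambda'\subset\Lambda''$ in $N/N_2$. For $\psi\in\Hom(\Lambda',k)$, the corestriction of $\psi$ from $N'$ to $N''$ is
$$n\longmapsto\psi([N'':N']\,\bar n).$$
\end{lem}

\begin{proof}
Put $N_1=N'(N''\cap N_2)$. The character $\psi$ is defined on $N_1$, so its corestriction from $N'$ to $N_1$ is $[N_1:N']\psi$. Corestriction from $N_1$ to $N''$ commutes with inflation from $\Lambda'\subset\Lambda''$. Since $\Lambda''$ is abelian, the transfer $\Lambda''\to\Lambda'$ is multiplication by $[\Lambda'':\Lambda']=[N'':N_1]$.
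\end{proof}

The following argument is of a kind familiar from the theory of ordinary parts.

\begin{propn}\label{invts}
Let $\pi$ be a representation of $G$. If $H^0_c(N,\pi)$ contains a non-torsion element, then $\pi^I$ contains an infinite-dimensional cyclic $\cH$-submodule.
\end{propn}

\begin{proof}
Write $I=N_0^-I_MN_0$ for the Iwahori decomposition, and define an operator on $\pi^{N_0}$ by
$$hv=\sum_{n\in N_0/zN_0z^{-1}}nzv.$$
It commutes with $I_M$. The groups $z^{-j}N_0z^j$ exhaust $N$. If we identify their invariants with $\pi^{N_0}$ by means of $z^j$, the transition maps become $h$. Hence $H^0_c(N,\pi)=\pi^{N_0}[h^{-1}]$, with $z$ acting as $h$.

By hypothesis, the quotient of $\pi^{N_0}$ by its $k[h]$-torsion is nonzero. Since $I_M$ is pro-$p$, there is a non-torsion $v\in\pi^{N_0}$ such that the finitely many vectors $mv-v$, for $m\in I_M$, are torsion. After multiplying $v$ by a nonzero polynomial in $h$, we may assume that $I_M$ fixes $v$.

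For large $j$, the vector $v$ is also fixed by $z^{-j}N_0^-z^j$. Then $z^jv$ is fixed by
$$N_0^-I_M(z^jN_0z^{-j})=I\cap z^jIz^{-j}.$$
The map $N_0/z^jN_0z^{-j}\to I/(I\cap z^jIz^{-j})$ is bijective, so $w=h^jv$ is $I$-invariant. The same bijection for $j=1$ shows that $h$ agrees with $T_z$ on $\pi^I$. Thus $w\cH$ contains the infinite-dimensional space $k[h]w$.
\end{proof}

\section{Groups of Rank One}\label{rankone}

\begin{propn}\label{A1}
Suppose that $\bG$ has semisimple $F$-rank one, and let $\bU$ be the unipotent radical of a minimal parabolic subgroup containing $\bS$. If $F\neq\qp$ or $\dim\bU\geq2$, then $G$ satisfies $(\dagger)$.
\end{propn}

\begin{proof}
The building is a tree. Number the vertices $x_j$, $j\in\bbZ$, of the apartment so that $C=[x_0,x_1]$ and $U$ fixes the end $j\to-\infty$. The $x_j$ represent both the $U$-orbits and the $I$-orbits of vertices. Their stabilizers $U_j\subset U$ form a strictly decreasing sequence of compact open pro-$p$ groups with trivial intersection. The neighbors of $x_j$ are $x_{j-1}$ and the $ux_{j+1}$ for $u\in U_j/U_{j+1}$.

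Let $V$ be the vector space with basis the set of all vertices, and let $\theta\in\End_G(V)$ send a vertex to the sum of its neighbors. Considering a vertex of the support farthest from $x_0$ shows that $\theta$ is injective. The space $V^I$ has as a basis the orbit sums $e_j$ of the $x_j$. We have $\theta e_j\in e_{j+1}+ke_{j-1}$ for $j\geq1$, and $\theta e_j\in e_{j-1}+ke_{j+1}$ for $j\leq0$. So $\mm=V^I/\theta V^I$ is spanned by $e_0$ and $e_1$. By Corollary \ref{vertices}, there is an exact sequence
\begin{equation}\label{ses1}
0\longrightarrow V\stackrel{\theta}{\longrightarrow}V\longrightarrow\cT(\mm)\longrightarrow0.
\end{equation}

Let $\alpha$ be the reduced root occurring in $\bU$, and choose $\nu$ with $m=\langle\alpha,\nu\rangle>0$. We apply Section \ref{coh} with $t=p$ if $F$ has characteristic $0$, and with $t$ a uniformizer otherwise. Then $N=U$, and $zx_j=x_{j+d}$ for some $d>0$. Lemma \ref{shapiro} gives
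$$H^1_c(U,V)=\bigoplus_{j\in\bbZ}\Hom(U_j,k),\qquad\theta=a+b,$$
where $a$ is corestriction from $U_j$ to $U_{j-1}$ and $b$ is restriction from $U_j$ to $U_{j+1}$. Since $z$ shifts the summands, this space has no nonzero torsion. Since $p$ divides $[U_j:U_{j+1}]$, we have $ab=0$, and hence
\begin{equation}\label{power}
\theta^n=\sum_{i=0}^nb^{n-i}a^i.
\end{equation}

The quotient $U/U_{2\alpha}$ is a nonzero $F$-vector space on which $z$ acts by $t^m$ (\cite[\S21]{Bor91}); here $U_{2\alpha}=1$ if $2\alpha$ is not a root. Let $\Lambda$ be the image of $U_0$ in this quotient. Choose a nonzero $\psi\in\Hom(\Lambda,k)$ and view it in $\Hom(U_0,k)$. By Lemma \ref{transfer},
$$(a^d\psi)(u)=\psi([U_{-d}:U_0]\,\bar u)\qquad(u\in U_{-d}).$$
If $F$ has characteristic $p$, this is zero because $p\bar u=0$. Otherwise, $U$ has dimension at least $2$ over $\qp$, so $[U_{-d}:U_0]=[z^{-1}U_0z:U_0]$ is divisible by $p^{2m}$. As $\bar u\in p^{-m}\Lambda$ and $\psi(p\Lambda)=0$, we again get zero. Thus $a^d\psi=0$.

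By continuity, every element of $H^1_c(U,V)$ is killed by a power of $b$. So \eqref{power} gives $\theta^n\psi=0$ for large $n$, and $\theta$ has nonzero kernel on $H^1_c(U,V)$. By \eqref{ses1}, the space $H^0_c(U,\cT(\mm))$ surjects onto this kernel. It therefore contains a non-torsion element, and Proposition \ref{invts} applies.
\end{proof}

\section{Groups of Rank Two}\label{ranktwo}

In this section $F=\qp$, and $\bG$ is split, simple and adjoint of rank two. We put $K=\bG(\zp)$, the stabilizer of a hyperspecial vertex $x$ of $C$. We take $I$ to be the preimage in $K$ of $\bU(\fp)$, where $\bU$ is the unipotent radical of the standard Borel subgroup.

\subsection{Type $A_2$}

Let $G=\mathrm{PGL}_3(\qp)$. The space $V=k[G/K]$ has as a basis the homothety classes of lattices in $\qp^3$. Let $\theta_1$ send a lattice to the sum of its sublattices of index $p$, and let $\theta_2$ send it to the sum of the lattices containing it with index $p$. These are the two spherical Hecke operators, and they commute.

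The first part of the next lemma is contained in the flatness theorem of Bella\"iche and Otwinowska (\cite{BO03}; see also \cite{GK14}). We include a proof.

\begin{lem}\label{regular}\hfill
\begin{enumerate}
\item The operator $\theta_2$ is injective on $V$, and $\theta_1$ is injective on $V/\theta_2V$.
\item The module $V^I/(\theta_1V^I+\theta_2V^I)$ is finite-dimensional.
\end{enumerate}
\end{lem}

\begin{proof}
For $a,b\geq0$, the stabilizer in $K$ of $\mathrm{diag}(p^{a+b},p^b,1)x$ is
$$K_{a,b}=\{g\in K: g_{12}\in p^a\zp,\ g_{23}\in p^b\zp,\ g_{13}\in p^{a+b}\zp\}.$$
By the Cartan decomposition, $V=\bigoplus_{a,b} V_{a,b}$, where $V_{a,b}$ is the space of functions on $K/K_{a,b}$. Give $V_{a,b}$ the degree $a+b$, which is the distance to $x$ in the $1$-skeleton. A vertex in position $(a+1,b)$ or $(a,b+1)$ has exactly one neighbor in position $(a,b)$. Consequently, modulo terms of degree at most $a+b$, the operators $\theta_1$ and $\theta_2$ act on $V_{a,b}$ as the inclusions
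$$t_1:V_{a,b}\hookrightarrow V_{a+1,b},\qquad t_2:V_{a,b}\hookrightarrow V_{a,b+1}$$
of spaces of functions on $K$. In particular, both operators are injective and raise the degree by exactly one.

The group $K_{a,b}$ is generated by the lower triangular matrices in $K$ and the elementary subgroups $u_{12}(p^a\zp)$, $u_{23}(p^b\zp)$ and $u_{13}(p^{a+b}\zp)$. The last of these consists of commutators of the previous two. Hence $K_{a+1,b}$ and $K_{a,b+1}$ generate $K_{a,b}$, which means that
\begin{equation}\label{intersect}
V_{a+1,b}\cap V_{a,b+1}=V_{a,b}
\end{equation}
as spaces of functions on $K$. Now suppose $\theta_1f=\theta_2f'$, with $f$ of degree $d$. Then $f'$ also has degree $d$, and the components of top degree satisfy $t_1f_d=t_2f'_d$. By \eqref{intersect}, we have $f_d=t_2g$ and $f'_d=t_1g$ for some $g\in V$. Replacing $(f,f')$ by $(f-\theta_2g,f'-\theta_1g)$ lowers the degree, and by induction $f\in\theta_2V$. This proves (1).

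The first congruence subgroup $K(1)$ is normal in $K$ and contained in $I$. Thus $V_{a,b}^I$ is the space of functions on $I\backslash K/K(1)K_{a,b}$. The group $K(1)K_{a,b}$ depends only on which of $a$ and $b$ vanish. So $t_1$ is bijective on $I$-invariants when $a\geq1$, and so is $t_2$ when $b\geq1$. By induction on the degree, the quotient in (2) is spanned by the $V^I_{a,b}$ with $a,b\leq1$.
\end{proof}

\begin{propn}\label{A2}
Let $W=V/(\theta_1V+\theta_2V)$ be the universal supersingular representation of trivial weight. Then $W^I$ contains an infinite-dimensional cyclic submodule. Consequently, $\mathrm{PGL}_3(\qp)$ satisfies $(\dagger)$.
\end{propn}

\begin{proof}
The second claim follows from the first, by Corollary \ref{vertices} and Lemma \ref{regular}(2).

We apply Section \ref{coh} with $z=\mathrm{diag}(p,p,1)$. Then $MN$ is the affine group of $N=\qp^2$, and $z$ acts on $N$ as multiplication by $p$. Each vertex is represented by a unique lattice $\mathcal L\subset\qp^2\oplus\qp$ whose projection to $\qp$ is $\zp$. The set $\{u\in \qp^2:(u,1)\in\mathcal L\}$ is a coset of a lattice $\Lambda\subset\qp^2$. This identifies the vertices, $MN$-equivariantly, with all such cosets $u+\Lambda$. Listing the $p^2+p+1$ sublattices and superlattices of index $p$ gives
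\begin{align*}
\theta_1(u+\Lambda)&=(u+p^{-1}\Lambda)+\sum_{\Lambda'}\ \sum_{u'\in(u+\Lambda)/\Lambda'}(u'+\Lambda'),\\
\theta_2(u+\Lambda)&=\sum_{\Lambda'}(u+p^{-1}\Lambda')+\sum_{u'\in(u+\Lambda)/p\Lambda}(u'+p\Lambda).
\end{align*}
Here and below, $\Lambda'$ runs over the $p+1$ sublattices of index $p$ in $\Lambda$.

By Lemma \ref{shapiro}, the space $E=H^1_c(N,V)$ is $\bigoplus_\Lambda\Hom(\Lambda,k)$. We write $[\Lambda,\psi]$ for the element $\psi$ of the summand indexed by $\Lambda$, so that $z^{-1}[\Lambda,\psi]=[p^{-1}\Lambda,\psi(p\,\cdot)]$. Lemmas \ref{shapiro} and \ref{transfer} give
\begin{align*}
\theta_1[\Lambda,\psi]&=[p^{-1}\Lambda,\psi(p^2\,\cdot)]+\sum_{\Lambda'}[\Lambda',\psi|_{\Lambda'}],\\
\theta_2[\Lambda,\psi]&=\sum_{\Lambda'}[p^{-1}\Lambda',\psi(p\,\cdot)]+[p\Lambda,\psi|_{p\Lambda}].
\end{align*}
Since $\psi(p\Lambda)=0$, the two terms outside the sums vanish. Therefore
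\begin{equation}\label{proportional}
\theta_1=z\theta_2\quad\text{on }E.
\end{equation}

We claim that $E/\theta_2E=E/\theta_1E$ contains a non-torsion element. Fix a lattice $\Lambda_0$, and measure distances between lattices in the tree of homothety classes. Let $\xi\in E$ be nonzero, and let $[\Lambda,\psi]$ be a nonzero component of $\xi$ at maximal distance from $\Lambda_0$. At least $p$ of the $\Lambda'$ are farther from $\Lambda_0$ than $\Lambda$ is, and $\psi$ vanishes on at most one of them. At any of the others, the component of $\theta_1\xi$ is $\psi|_{\Lambda'}\neq0$. So no nonzero element of $\theta_1E$ is supported on the homothety class of $\Lambda_0$. It follows that $[\Lambda_0,\psi_0]$ is non-torsion in $E/\theta_1E$ for any $\psi_0\neq0$.

Put $V'=V/\theta_2V$. By Lemma \ref{regular}(1), we have exact sequences
$$0\longrightarrow V\stackrel{\theta_2}{\longrightarrow}V\longrightarrow V'\longrightarrow0,\qquad 0\longrightarrow V'\stackrel{\theta_1}{\longrightarrow}V'\longrightarrow W\longrightarrow0.$$
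The first embeds $E/\theta_2E$ in $H^1_c(N,V')$, and by \eqref{proportional} the image is killed by $\theta_1$. The second shows that $H^0_c(N,W)$ surjects onto the kernel of $\theta_1$ on $H^1_c(N,V')$. Hence $H^0_c(N,W)$ contains a non-torsion element, and we conclude by Proposition \ref{invts}.
\end{proof}

\subsection{Types $B_2$ and $G_2$}

Suppose now that $\bG$ has type $B_2$ or $G_2$. Let $\alpha$ be the short simple root and $\beta$ the long one. Let $J\subset S_x$ consist of the panel corresponding to $\alpha$, and put
$$Y=Y(x,J),\qquad\mm=\mm(x,J),\qquad\pi=\cT(\mm)=\cind_K^GY.$$
The group $K$ acts on $Y$ through $\bG(\fp)$.

\begin{lem}\label{reducible}
The representation $Y$ is nonzero and reducible.
\end{lem}

\begin{proof}
The relations \eqref{rel} make sense over $\bbZ$. So $\dim Y$ is at least the dimension $d_0$ of the $\mathbb Q$-vector space with the same presentation. As the braid relation has even length, the Iwahori--Hecke algebra of $\bG(\fp)$ over $\mathbb Q$ has a character with $T_{s_\alpha}\mapsto-1$ and $T_{s_\beta}\mapsto p$. The number $d_0$ is the degree of the corresponding constituent of the permutation representation on chambers. Let $d_1$ be the dimension of the Weyl module of highest weight $(p-1)\varpi_\alpha$, where $\varpi_\alpha$ is the fundamental weight attached to $\alpha$. The tables of generic degrees (\cite[Chapter 13]{Car85}) and Weyl's dimension formula give
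$$\begin{array}{lll}
B_2:& d_0=\frac12\,p(p^2+1),& d_1=\frac16\,p(p+1)(p+2),\\[4pt]
G_2:& d_0=\frac13\,p(p^4+p^2+1),\quad& d_1=\frac1{120}\,p(p+1)(p+2)(p+3)(2p+3).
\end{array}$$
For $p\geq2$ we have $(p+1)(p+2)\leq3p^2$ and $(p+1)(p+2)(p+3)(2p+3)\leq27p^4$. Hence $d_1<d_0$ in both cases.

Suppose $Y$ were irreducible. We use the standard description of irreducible representations in the defining characteristic (\cite{Hum06}). The $\bU(\fp)$-invariants of $Y$ form a line, which is spanned by $v_C$. This vector generates $Y$ under the simply connected cover of $\bG$, so $Y$ is irreducible for the $\fp$-points of that cover. It is thus the simple module of some $p$-restricted highest weight $\lambda$. For a simple root $\gamma$, the span of $v_C$ under the corresponding $\mathrm{SL}_2(\fp)$ has dimension $\langle\lambda,\gamma^\vee\rangle+1$. By \eqref{rel}, this span is trivial for $\beta$ and is the Steinberg representation for $\alpha$. So $\lambda=(p-1)\varpi_\alpha$, and $\dim Y\leq d_1<d_0$, a contradiction.
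\end{proof}

Fix a maximal proper subrepresentation $Y'$ of $Y$; by the lemma, it is nonzero. Put $\pi'=\cind_K^GY'=\bigoplus_yY'_y$. The center $\cZ$ acts on $\mm$ by $\cH$-endomorphisms, and hence on $\pi=\cT(\mm)$ by $G$-endomorphisms.

\begin{lem}\label{scalar}
Every $\zeta\in\cZ$ acts on $\pi'$ by a scalar.
\end{lem}

\begin{proof}
We first show that $\zeta$ preserves $\pi'$. The irreducible representation $Y/Y'$ has nonzero $I$-coinvariants, so it embeds in $k[K/I]$. This gives a $G$-map $f:\pi\to\cC$ with kernel $\pi'$. The generator $v$ of $\mm$ has image $f(v)\in\cC^I=\cH$, and $f(v\zeta)=f(v)\zeta=\zeta f(v)$ because $\zeta$ is central. As $v$ generates $\pi$, the map $f$ intertwines the actions of $\zeta$ on $\pi$ and on $\cC$. Hence $\zeta\pi'\subset\pi'$.

For $y\in Gx$ with $y\neq x$, let $\mathfrak f(y)$ be the smallest facet containing an initial piece of the segment from $y$ to $x$. Since the rank is two, it is a panel or a chamber. Let $Y_y^\flat\subset Y_y$ be the span of the $v_{y,c}$ with $c\supset\mathfrak f(y)$. By \eqref{rel}, this is either a line or a Steinberg representation of $\mathrm{SL}_2(\fp)$. In either case, it is irreducible under the stabilizer of $\mathfrak f(y)$ in $G_y$. It is not contained in $Y'_y$, because each $v_{y,c}$ generates $Y_y$. Thus $Y_y^\flat\cap Y'_y=0$, and
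$$\pi^\flat=\bigoplus_{y\neq x}Y_y^\flat$$
is a $K$-subrepresentation of $\pi$ with $\pi^\flat\cap\pi'=0$. Since $x\in C$, the chamber $c(y)$ contains $\mathfrak f(y)$. So $e_y\in\pi^\flat$ for all $y\neq x$.

By Lemma \ref{cyclic}, the vector $v\zeta$ is a linear combination of the $e_y$, and $e_x=v$. After subtracting a scalar from $\zeta$, we may assume that $v\zeta\in\pi^\flat$. As $v$ generates $Y$ under $K$, we obtain $\zeta Y\subset\pi^\flat$. Then $\zeta Y'\subset\pi^\flat\cap\pi'=0$, so $\zeta$ kills $\pi'$.
\end{proof}

It remains to show that $\pi'$ survives when $\mm$ is replaced by a suitable finite-dimensional quotient. We do this by placing $\pi$ in a finite-dimensional vector space over a division ring. Cocompact lattices were used to construct supersingular representations in \cite{HKV20}, and the passage from a congruence subgroup to the fraction field of an Iwasawa algebra appears in \cite{FL06}.

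\begin{lem}\label{lattice}
There is a torsion-free, discrete, cocompact subgroup $\Gamma\subset G$ such that $k[\Gamma]$ embeds in a division ring.
\end{lem}

\begin{proof}
Let $L$ be a real quadratic field in which $p$ splits into two places $\mathfrak p$ and $\mathfrak q$. By \cite[Theorem B]{BH78}, forms of an absolutely simple adjoint group over a number field may be prescribed at finitely many places. So there is an $L$-form $\mathbf H$ of $\bG$ that is split at $\mathfrak p$ and compact at both real places. Choose a compact open subgroup $\prod_{w\neq\mathfrak p}K_w$ of the finite adelic points away from $\mathfrak p$, with $K_{\mathfrak q}$ a uniform pro-$p$ group. Let $\Gamma$ be its intersection with $\mathbf H(L)$. Since $\mathbf H$ is compact at infinity, $\Gamma$ is discrete and cocompact in $\mathbf H(L_{\mathfrak p})=G$.

The group $\Gamma$ also embeds in $K_{\mathfrak q}$. Hence it is torsion-free, and $k[\Gamma]$ embeds in $\fp[[K_{\mathfrak q}]]$. The latter ring is noetherian and has no zero divisors (\cite[Corollary 7.25]{DDMS99}), so it has a division ring of fractions.
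\end{proof}

\begin{propn}\label{B2G2}
There is a finite-dimensional quotient $\nn$ of $\mm$ such that $\pi'$ embeds in $\cT(\nn)$. Consequently, $G$ satisfies $(\dagger)$.
\end{propn}

\begin{proof}
By (H2) and Lemma \ref{scalar}, the algebra $\cZ$ has generators $\zeta_1,\ldots,\zeta_r$ which kill $\pi'$. Take $\Gamma$ as in Lemma \ref{lattice}, and a division ring $D\supset k[\Gamma]$. The group $\Gamma$ acts freely on $G/K$ with finitely many orbits, so $\pi$ is a free $k[\Gamma]$-module of finite rank. Thus $\pi$ embeds in the finite-dimensional $D$-vector space $\pi_D=D\otimes_{k[\Gamma]}\pi$, on which the $\zeta_i$ act as commuting $D$-linear maps.

Let $n=\dim_D\pi_D$. By Fitting's lemma, $\pi_D=\ker(\zeta_i^n)\oplus\zeta_i^n\pi_D$ for each $i$. The projections onto the first summands commute with one another. Their product is the identity on $\pi'$ and kills each $\zeta_i^n\pi$. Hence $\pi'$ embeds in
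$$\pi\big/\textstyle\sum_i\zeta_i^n\pi=\cT(\nn),\qquad\text{where }\nn=\mm\big/\sum_i\mm\zeta_i^n.$$
The module $\nn$ is finite-dimensional by (H2).

Finally, take a nonzero $v'\in(Y')^I$, and let $z=\nu(p)$ with $\nu$ regular and dominant. Put $U_0=I\cap U=K\cap U$. Then
$$v'T_{z^j}=\sum_{u\in U_0/z^jU_0z^{-j}}uz^jv'$$
has exactly one nonzero term at each vertex of $U_0z^jx$. These sets of vertices are disjoint for distinct $j\geq0$, so $v'\cH\subset(\pi')^I$ is infinite-dimensional.
\end{proof}

\section{Equivalence of Categories}\label{equivs}

We return to arbitrary $F$, $\bG$ and $k$.

\begin{lem}\label{findlevi}
Suppose that $\bG^\is$ is nontrivial, and is not a power of $\mathbf{PGL}_2$ over $F=\qp$. Then some standard Levi subgroup $M$ of $G$ satisfies $(\dagger)$.
\end{lem}

\begin{proof}
We may assume that Proposition \ref{A1} applies to none of the Levi subgroups attached to a single simple root. Then $F=\qp$, the relative root system is reduced, and every root space of $\bS$ is a line.

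Consider an isotropic $F$-simple factor of the adjoint group, and a maximal $F$-torus in it containing a maximal split torus. Divide the absolute roots into the set $\Phi_0$ of those that are trivial on the split torus, and its complement $\Phi_1\neq\emptyset$. An element of $\Phi_1$ is determined by its restriction to the split torus. It is therefore fixed by the Galois group, and by the reflections attached to $\Phi_0$. So $\Phi_0\sqcup\Phi_1$ is a Galois-stable orthogonal decomposition, and $F$-simplicity forces $\Phi_0=\emptyset$. The Galois action on the roots is then trivial, and the factor is split.

By hypothesis, one of these split factors has rank at least two. Let $\bM$ be the Levi subgroup attached to two adjacent simple roots of that factor. Then $\bM^\is$ is split of type $A_2$, $B_2$ or $G_2$. It satisfies $(\dagger)$ by Proposition \ref{A2} or \ref{B2G2}, and so does $M$ by Lemma \ref{change}(2).
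\end{proof}

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item The functor $\cI:\Rep_k^I(G)\to\Mod\cH$ is an equivalence of categories.
\item The category $\Rep_k^I(G)$ is abelian.
\item The category $\Rep_k^I(G)$ is stable under passing to subrepresentations.
\item The representation $\cT(\mm)$ is admissible for every finite-dimensional $\cH$-module $\mm$.
\item Either $\bG^{\is}$ is trivial, or $F=\qp$ and $\bG^{\is}\cong(\mathbf{PGL}_2)^r$ for some $r$.
\end{enumerate}
\end{thm}

\begin{proof}
(5)$\Rightarrow$(1). By Lemma \ref{change}(1), we may replace $\bG$ by the simply connected cover of $\bG^\is$. The case of the trivial group is clear, so let $G=\mathrm{SL}_2(\qp)^r$. For $r=1$, Ollivier and Schneider proved that $\cI$ is an equivalence, for every $p$ and every field of characteristic $p$ (\cite{OSc18}, stated in \S0.2). In general, $\cC$ and $\cH$ are the tensor products of the objects $\cC_i$ and $\cH_i$ attached to the factors, so that
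$$\cT(\mm)=(\cdots(\mm\otimes_{\cH_1}\cC_1)\otimes_{\cH_2}\cdots)\otimes_{\cH_r}\cC_r.$$
By the case $r=1$, taking invariants under the last factor of $I$ removes the last tensor factor. By induction $\eta_\mm$ is bijective, and Lemma \ref{unit} gives (1).

Condition (1) clearly implies (2), and it implies (4) by Lemma \ref{unit}.

(2)$\Rightarrow$(3). Let $\pi'\subset\pi$ with $\pi\in\Rep^I_k(G)$, and let $\pi''$ be generated by $(\pi')^I$. In $\Rep_k^I(G)$, the map $\pi\to\pi/\pi'$ is an epimorphism with kernel $\pi''$, and the cokernel of $\pi''\to\pi$ is $\pi/\pi''$. In an abelian category, an epimorphism is the cokernel of its kernel. So $\pi'=\pi''$.

Finally, suppose that (5) fails. By Lemmas \ref{findlevi} and \ref{dagger}, both (3) and (4) fail for a standard Levi subgroup. By Lemma \ref{levi}, they fail for $G$.
\end{proof}

\begin{cor}\label{rings}
Conditions \textnormal{(1), (2), (3)} and \textnormal{(5)} remain equivalent if $k$ is replaced by a nonzero commutative ring $R$ in which $p$ is nilpotent.
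\end{cor}

\begin{proof}
A nonzero smooth $R$-representation of $I$ still has nonzero invariants. So Lemma \ref{unit} and the implications (1)$\Rightarrow$(2)$\Rightarrow$(3) hold with the same proofs. Condition (3) over $R$ implies (3) over any residue field $R/\mathfrak a$ with $\mathfrak a$ maximal, and hence implies (5).

Assume (5), and let $p^nR=0$. The objects $\cC$ and $\cH$ over $R$ come from those over $\bbZ/p^n$ by extension of scalars. Thus $\cT(\mm)$ and $\eta_\mm$ may be computed over $\bbZ/p^n$, and we may assume $R=\bbZ/p^n$. By the theorem, $\eta_\mm$ is bijective when $p\mm=0$. For an inclusion $\mm'\subset\mm$ of such modules, the kernel of $\cT(\mm')\to\cT(\mm)$ has no nonzero invariants. So $\cC/p$ is flat over $\cH/p$. As $\cC$ and $\cH$ are free over $R$, we obtain, for every $\cH$-module $\mm$,
$$\mathrm{Tor}_1^{\cH}(\mm/p\mm,\cC)=\mathrm{Tor}_1^{\cH/p}(\mm/p\mm,\cC/p)=0.$$
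Therefore the sequence $0\to\cT(p\mm)^I\to\cT(\mm)^I\to\cT(\mm/p\mm)^I$ is exact. By a diagram chase and induction on the power of $p$ that kills $\mm$, the unit $\eta_\mm$ is bijective.
\end{proof}

\end{document}
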